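\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Exm}[Thm]{Example}
\newtheorem*{Def}{Definition}

\newcommand{\Cs}{C$^\ast$}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\IB}{\mathbb B}
\newcommand{\IC}{\mathbb C}
\newcommand{\IK}{\mathbb K}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fF}{\mathfrak F}
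\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\ep}{\epsilon}

\title[Uniqueness of modular flows]{Uniqueness of modular flows on Kirchberg algebras and of trace-scaling flows on their cores}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary~46L55, Secondary~46L35}
\keywords{Flows, KMS states, Kirchberg algebras, stably projectionless \Cs-algebras.}

\begin{document}
\begin{abstract}
We prove a \Cs-algebraic counterpart of the uniqueness of the injective factor of type III$_1$.
Consider a $\cZ$-stable flow on a unital Kirchberg algebra whose crossed product is simple and has a unique trace up to scalars.
We show that such a flow is determined, up to cocycle conjugacy, by the inverse temperature of its KMS state.
The universal coefficient theorem is not needed for this, and when it holds, every nonzero inverse temperature occurs.
Dually, on simple nuclear \Cs-algebras with a unique trace, $\cZ$-stable trace-scaling flows with simple traceless crossed product have the Rokhlin property and are classified by Kasparov theory.
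\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
The continuous decomposition turns a factor of type III$_1$ into a trace-scaling flow on a factor of type II$_\infty$.
By the work of Connes and Haagerup \cite{Haa}, there is only one such flow in the injective case.
Kishimoto and Kumjian \cite{KK1}, \cite{KK2} found the same pattern among simple \Cs-algebras.
Certain quasi-free flows on the Cuntz algebras have a unique KMS state.
Their crossed products are simple and stably projectionless, with a unique trace, which the dual flow scales.
This suggests a Tomita--Takesaki theory in which Kirchberg algebras take the place of type III factors.
Suzuki \cite{Suz} extended the construction to Pimsner algebras and obtained amenable actions on stably projectionless simple \Cs-algebras from it.
He also pointed to such a theory as a likely tool for their classification.
What the theory has lacked is a uniqueness theorem.

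The known classification results do not reach these flows.
Szab\'o \cite{Sz3} classified Rokhlin flows on Kirchberg algebras and on KK-contractible classifiable \Cs-algebras.
The first of these results is now part of the dynamical Kirchberg--Phillips theorem of Gabe and Szab\'o \cite{GS2}.
However, Rokhlin flows have no KMS states at nonzero inverse temperature.
Whether the dual, trace-scaling flows have the Rokhlin property is asked at the end of the introduction of \cite{Sz3}.
Gardella's recent classification \cite{Gar} concerns discrete groups acting on unital stably finite algebras.
The theorem of Houdayer and Marrakchi \cite{HM} concerns flows on the hyperfinite II$_1$ factor.

The purpose of this article is to prove the missing uniqueness theorem.
A flow $\alpha$ is \emph{$\cZ$-stable} if it is cocycle conjugate to $\alpha\otimes\id_\cZ$, where $\cZ$ is the Jiang--Su algebra.
\begin{Def}
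A flow $\alpha$ on a unital Kirchberg algebra $A$ is \emph{modular} if it is $\cZ$-stable and its \emph{core} $A\rtimes_\alpha\IR$ is simple and has exactly one tracial weight up to scalars.
Such a flow has exactly one KMS state.
If its inverse temperature is $\beta$, we call the flow \emph{$\beta$-modular}.
\end{Def}

\begin{ThmA}
Let $A$ be a unital Kirchberg algebra and let $\beta\neq0$.
Any two $\beta$-modular flows on $A$ are cocycle conjugate.
If $A$ satisfies the universal coefficient theorem, then such a flow exists.
\end{ThmA}

\begin{ThmB}
Let $D$ be a simple, separable, nuclear, stable, $\cZ$-stable \Cs-algebra with exactly one tracial weight $\tau$ up to scalars.
Let $\theta$ be a flow on $D$ with $\tau\circ\theta_t=e^{-t}\tau$.
The following are equivalent.
\begin{enumerate}[\upshape(1)]
\item $\theta$ has the Rokhlin property.
\item $\theta$ is $\cZ$-stable, and $D\rtimes_\theta\IR$ is simple and has no tracial weight.
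\end{enumerate}
Two such systems $(D_1,\theta_1)$, $(D_2,\theta_2)$ satisfying these conditions are cocycle conjugate if and only if $D_1$ and $D_2$ are KK-equivalent.
\end{ThmB}

Theorem B applies in particular to the stabilized Razak--Jacelon algebra $\cW\otimes\IK$.
It answers Szab\'o's question for a unique trace by a necessary and sufficient condition.
We stress that $\cZ$-stability of the flow is a hypothesis.
As in the Elliott program, it can always be arranged by tensoring with $\cZ$.
We do not know whether it follows from $\cZ$-stability of the algebra and of the crossed product.

We briefly describe the proof.
The equicontinuous sequence algebra of a Kirchberg algebra with a modular flow is not simple, because the sequences which are null for the KMS state form an ideal $J$.
We use this ideal as Schafhauser \cite{Sch} and Carri\'on et al.\ \cite{CGSTW} use the trace-kernel ideal (see \cite{Gar} for discrete groups).
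Modulo $J$ we apply Haagerup's theorem, and inside $J$ we apply the stable uniqueness theorem of \cite{GS1}.
The main work is an absorption theorem for $J$ (Theorem \ref{Thm:abs}), which replaces property (SI) of Matui and Sato \cite{MS}.
It rests on three steps.

First, we control the ideals of crossed products of tensor product flows (Section \ref{section:ideal}).
The averaging used there is close to Marrakchi's approach to the bicentralizer \cite{Mar}, and Lemma \ref{Lem:res} is modelled on the resonance argument of \cite{HM}.
Second, we prove a norm version of Haagerup's Dixmier property (Section \ref{section:avg}).
Third, we compress long sums to single elements by means of the random matrix theorem of Haagerup and Thorbj{\o}rnsen \cite{HT} (Section \ref{section:abs}).
The examples which give existence are those of \cite{Suz}, for a critical choice of parameters.

\subsection*{Notations}
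Let $\alpha$ be a flow on a \Cs-algebra $A$.
\begin{itemize}
\item $\delta$ denotes the generator of the flow under discussion. For $g\in L^1(\IR)$, put $\alpha_g:=\int g(t)\alpha_t\,dt$.
\item $\lambda_t=e^{itH}$ denotes the canonical unitary group of a crossed product, and also the regular representation of $\IR$. The dual flow satisfies $\hat\alpha_p(H)=H+p$.
\item For $h=h^\ast\in A$, the flow $\alpha^h$ is the one implemented by $H+h$. For a cocycle $u$, put $\alpha^u_t:=\Ad u_t\circ\alpha_t$.
\item Tracial weights are nonzero, lower semi-continuous, and densely defined.
\item A \emph{row} in $A$ is a finite family $x=(x_k)$, regarded as a vector in a Hilbert $A$-module. We put
\[\ip{x,ay}:=\sum_kx_k^\ast ay_k,\quad \|x\|:=\|\ip{x,x}\|^{1/2},\quad R_x(b):=\sum_kx_kbx_k^\ast.\]
The product of two rows is $xy:=(x_ky_l)_{k,l}$. We also use rows with a continuous index; these are to be replaced by Riemann sums.
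\item Let $A$ be unital and let $D$ carry a flow. An \emph{$A$-$D$-correspondence} is a countably generated Hilbert $D$-module with a unital left action of $A$ and a compatible flow $V$.
\end{itemize}

\section{Preliminaries}
\subsection{Modular flows}\label{subsection:mod}
Let $\gamma$ be a modular flow on $B$, and let $\tau$ be a tracial weight on $B\rtimes\IR$.
By uniqueness, $\tau\circ\hat\gamma_p=e^{-\beta p}\tau$ for some $\beta$.
Scaled tracial weights correspond bijectively to KMS weights (see \cite{Suz}, Theorem 2.3).
Hence $\gamma$ has a unique KMS state $\varphi$, of inverse temperature $\beta$.
As $B$ has no tracial state, $\beta\ne0$.
After rescaling time, \emph{we assume throughout that $\beta=1$}.
We normalize $\tau$ so that
\begin{equation}\label{eq:trace}
\tau(g(H)bg(H))=\varphi(b)\int_\IR g(p)^2e^p\,dp\quad\text{for }b\in B,\ g\in C_c(\IR)_+.
\end{equation}
With $H+h$ in place of $H$, this formula gives the perturbed KMS functional $\varphi^h$ of $\gamma^h$.
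It is not normalized, but $e^{-\|h\|}\le\varphi^h(1)\le e^{\|h\|}$.

A flow is $\cZ$-stable if and only if $\cZ$ embeds unitally into the fixed points of its central sequence algebra \cite{Sz1}.
The Rokhlin property means that the central sequence algebra contains unitary eigenvectors for all real eigenvalues \cite{Ki2}, \cite{Sz3}.
Both properties are therefore invariant under equivariant Morita equivalence.
In particular, modularity passes to cocycle perturbations, matrix amplifications, and nonzero invariant corners.

\begin{Exm}\label{Exm:KK}
Fix $p_1,p_2>0$ with irrational ratio and $e^{-p_1}+e^{-p_2}=1$.
By \cite{KK1}, the flow $s_j\mapsto e^{ip_jt}s_j$ on $\cO_2$ has a simple crossed product with a unique tracial weight up to scalars.
Its tensor product with $\id_\cZ$ is a modular flow $\mu$ on $\cO:=\cO_2\otimes\cZ$.
\end{Exm}

\subsection{The injective factor of type III$_1$}\label{subsection:vN}
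Put $M:=\pi_\varphi(B)''$. The modular group of $\varphi$ is $(\gamma_{-t})_t$.
The algebra $M\rtimes\IR$ is a factor, since a nontrivial central projection would split $\tau$.
So $M$ is an injective factor of type III$_1$.
In particular $\gamma_t$ is outer for $t\ne0$.
We use the following facts.
\begin{enumerate}[\upshape(V1)]
\item There is only one injective factor of type III$_1$ with separable predual, and it is an infinite tensor product of matrix algebras \cite{Haa}.
\item For $a\in M$ and $\ep>0$, the scalar $\varphi(a)$ lies in the $\ast$-strongly closed convex hull of the elements $u^\ast au$, where $u$ is unitary and $\|u\varphi-\varphi u\|\le\ep$ (\cite{Haa}, Proposition 1.3 and Theorem 2.3).
\item Any two faithful normal states on $M$ are approximately unitarily conjugate in norm \cite{CS}. The Ocneanu ultrapower $M^\omega$ is a factor of type III$_1$ with the same property. Its modular groups and the norms $\|x\varphi-\varphi x\|$ are computed coordinatewise \cite{AH}.
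\item If $(x_n)$ is bounded in $M$, $c>0$, and $\|x_n\varphi-c\varphi x_n\|\to0$, then $\gamma_t(x_n)-e^{ipt}x_n\to0$ $\ast$-strongly, locally uniformly in $t$. Here $p$ depends only on $c$, and $p=0$ for $c=1$. The same holds for $\varphi^{h_n}$ and $\gamma^{h_n}$ when $(h_n)$ is bounded \cite{AH}.
\end{enumerate}

\subsection{Sequence algebras and morphisms}\label{subsection:seq}
Let $\fB$ be the subalgebra of $\ell^\infty(B)/c_0(B)$ on which $\gamma$ acts continuously.
Its elements are the classes of equicontinuous sequences (see \cite{Sz3}, Section 1).
Let $\iota\colon B\to\fB$ be the inclusion, and put
\[J:=\{(x_n)\in\fB:\varphi(x_n^\ast x_n+x_nx_n^\ast)\to0\}.\]
For each free ultrafilter $\omega$, the limit state $\varphi_\omega$ is a KMS state on $\fB$.
The set $J$ is the common kernel of the resulting maps $\fB\to M^\omega$, so it is an ideal.

By the Kaplansky density theorem and smoothing, a sequence as in (V4) defines an eigenvector in $\fB/J$.
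Averaging over intervals $[-L_n,L_n]$, with $L_n\to\infty$ slowly, shows that invariant self-adjoint elements of $\fB/J$ lift to invariant self-adjoint elements of $\fB$.

Let $\alpha$ be a modular flow on $A$.
A \emph{morphism} from $(A,\alpha)$ to $\fB$ is a pair $X=(\psi,u)$, where $\psi\colon A\to M_k(\fB)$ is a $\ast$-homomorphism and $u$ is a norm-continuous $\gamma$-cocycle in $M_k(\fB)$ with $\psi\circ\alpha_t=\gamma_t^u\circ\psi$.
It is \emph{equivalent} to $(\psi',u')$ if there is a matrix $w$ over $\fB$ with
\[w^\ast w=\psi(1),\quad ww^\ast=\psi'(1),\quad w\psi(a)=\psi'(a)w,\quad u'_t\gamma_t(w)=wu_t.\]
Every norm-continuous cocycle is cohomologous to a differentiable one.
So, up to equivalence, $\gamma^u$ acts coordinatewise by flows $\gamma^{h_n}$ with $(h_n)$ bounded, and $\psi(1)=(q_n)$ for $\gamma^{h_n}$-invariant projections $q_n$.
We say that $X$ has \emph{size} $c$ if $\varphi^{h_n}(q_n)\to c$, where $\varphi$ is extended to matrices by the unnormalized trace.

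Along $\omega$, this limit is $\varphi_\omega^u(\psi(1))$, where $\varphi^u_\omega$ is the functional on $M_k(M^\omega)$ with Connes cocycle $(u_{-t})_t$.
Hence the size is invariant under equivalence and depends only on $X$ modulo $J$.
It is additive under direct sums and multiplicative under composition.
Replacing $u_t$ by $e^{ipt}u_t$ multiplies it by $e^{-p}$.
As $\varphi_\omega^u$ is faithful and normal, $J$ does not change when $\gamma$ is replaced by $\gamma^u$.

\subsection{Kasparov theory and intertwining}\label{subsection:KK}
For a non-separable algebra $E$, let $\KK^\ast(A,E)$ be the direct limit of $\KK^\ast(A,E_0)$ over separable subalgebras $E_0\subset E$.
For nuclear $A$, the six-term exact sequences pass to this limit.
The next two facts concern flows on separable algebras.
\begin{enumerate}[\upshape(K1)]
\item The forgetful map $\KK^\IR(A,D)\to\KK(A,D)$ is bijective (\cite{Kas}, Theorem 5.9). Each class is represented by two cocycle representations $(\theta_0,v^0)$, $(\theta_1,v^1)$ of $A$ on $\ell^2(D)$ which agree modulo compact operators \cite{Tho}.
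\item Let $\psi_0,\psi_1$ be equivariant representations of $A$ on $\ell^2(D)$ which agree modulo compacts and have class $0$ in $\KK^\IR(A,D)$. Then there are a cocycle representation $\theta$ and unitaries $W_n$ in $1+\IK(\ell^2(D)\oplus\ell^2(D))$ which asymptotically conjugate $\psi_0\oplus\theta$ to $\psi_1\oplus\theta$. The $W_n$ are asymptotically invariant, locally uniformly in time (\cite{GS1}, main theorem).
\end{enumerate}
We also use two intertwining theorems from Section 4 of \cite{Sz4}.
\begin{enumerate}[\upshape(I1)]
\item Suppose that a unital morphism into $\fB$ is equivalent to each of its reindexings along maps $\mathbb N\to\mathbb N$ tending to infinity. Then it is equivalent to $\iota\circ\Phi$ for a unital cocycle morphism $\Phi\colon(A,\alpha)\to(B,\gamma)$.
\item If there are unital cocycle morphisms in both directions whose two composites are approximately unitarily equivalent to the identities, then the two flows are cocycle conjugate.
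\end{enumerate}

\section{Ideals of $(A\otimes N)\rtimes\IR$ and approximation of correspondences}\label{section:ideal}
In this section $A$ is unital, simple, separable, and nuclear.
We assume that $\alpha_t$ is outer for $t\ne0$ and that $A\rtimes_\alpha\IR$ is simple.

\begin{Thm}\label{Thm:ideal}
Let $\nu$ be a flow on a unital \Cs-algebra $N$, and put $C:=(A\otimes N)\rtimes_{\alpha\otimes\nu}\IR$.
Every non-degenerate representation of $C$ which is faithful on $N$ is faithful.
\end{Thm}

We need two lemmas.
Let $\Gamma_{t,p}$ be the automorphism of $C$ which acts by $\alpha_t$ on $A$, fixes $N$, and sends $\lambda_s$ to $e^{ips}\lambda_s$.

\begin{Lem}\label{Lem:inv}
Let $G\subset\IR^2$ be a coordinate axis or a lattice.
Let $I\subset C$ be a $\Gamma_G$-invariant ideal with $I\cap(N\rtimes\IR)=0$.
Then $I=0$.
\end{Lem}
\begin{proof}
Every ideal of $A\otimes N$ has the form $A\otimes N_0$. Hence $A\otimes N$ acts faithfully on $C/I$.
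If $G=\{0\}\times\IR$, then $I$ is induced from an ideal of $A\otimes N$, so $I=0$.

Let $G=\IR\times\{0\}$.
Represent $C/I$ faithfully so that $\Gamma_{t,0}$ is implemented by a unitary group $W_t$.
Then $(A,W_t)$ and $(N,\lambda_tW_t^\ast)$ are commuting covariant representations, and they define a representation of $(A\rtimes\IR)\otimes(N\rtimes\IR)$.
The first factor is simple and nuclear.
So this representation has the same kernel as the tensor product of a regular representation of $A\rtimes\IR$ and a representation of $N\rtimes\IR$ which is faithful on $N$.
By Fell's absorption principle, that tensor product is faithful on $C$. Hence $I=0$.

Let $G$ be a lattice, with dual lattice $G^\perp=\{(r,T):rt+Tp\in2\pi\IZ\text{ for }(t,p)\in G\}$.
Let $\Delta$ be the countable group of second coordinates of $G^\perp$.
Fix a Schwartz function $w>0$ and a real $h\in C_c^\infty(\IR)$.
The strictly convergent sum
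\[\Pi(c):=\sum_{(t,p)\in G}w(t)\,\Gamma_{t,p}(h(H)ch(H))\]
defines a positive map from $C$ to its multiplier algebra.
It is bounded, because $\sum_Gw(t)h(H+p)^2$ is bounded.

For $c$ in a dense subspace we have $h(H)ch(H)=\int b(s)\lambda_s\,ds$, where $b$ and all its derivatives under $\alpha\otimes\id$ are Schwartz functions.
Multiply each term of the sum by $k(H)$, with $k\in C_c^\infty(\IR)$, and apply Poisson summation.
This gives the norm convergent expansion
\[\Pi(c)=\mathrm{const}\sum_{(r,T)\in G^\perp}\Big(\int w(t)e^{-irt}(\alpha_t\otimes\id)(b(T))\,dt\Big)\lambda_T.\]
So $\Pi(C)$ lies in the image of the discrete crossed product $(A\otimes N)\rtimes\Delta$.

We claim that $(A\otimes N)\rtimes\Delta$ acts faithfully on $C/I$.
Suppose that $m\ge0$ is a nonzero element of the kernel, and let $m_0\in A\otimes N$ be its conditional expectation.
Choose a state $\chi$ of $N$ with $a:=(\id\otimes\chi)(m_0)\neq0$.
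Approximate $m$ within $\ep$ by a finite sum $\sum_j(a_j\otimes n_j)\lambda_{T_j}$.
Lemma 3.2 of \cite{Ki1} gives a positive contraction $x\in A$ with $\|xax\|>\|a\|-\ep$ for which $xa_j\alpha_{T_j}(x)$ is as small as we like whenever $T_j\ne0$.
Then $\|xmx-xm_0x\|<3\ep$.
But $xmx$ acts as zero on $C/I$, while $xm_0x$ acts with norm greater than $\|a\|-\ep$.
For small $\ep$ this is a contradiction.

Now let $c\in I_+$. Then $\Pi(c)$ acts as zero on $C/I$, so $\Pi(c)=0$.
Hence $h(H)ch(H)=0$ for all $h$, and $c=0$.
\end{proof}

Let $M\subset\IB(\cH)$ be a von Neumann algebra with a flow $\alpha=\Ad U$.
For $y\in M$, let $\tilde y$ act on $L^2(\IR,\cH)$ by $(\tilde y\xi)(s)=\alpha_s(y)\xi(s)$.
Let $P$ be the von Neumann algebra generated by all $\tilde y$ and all $1\otimes\lambda_t$, and put
\[Z:=P'\cap(M\vt\IB(L^2(\IR))).\]
Let $m_p$ be multiplication by $e^{ips}$.
The commuting flows $\alpha_t=\Ad(U_t\otimes1)$ and $\hat\alpha_p=\Ad(1\otimes m_p)$ preserve $Z$.

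\begin{Lem}\label{Lem:res}
Assume that $\alpha$ is ergodic on the center of $M$.
Then the group $G:=\{(t,p):\alpha_t=\hat\alpha_p\text{ on }Z\}$ contains a coordinate axis or a lattice.
\end{Lem}
\begin{proof}
An element of $Z$ fixed by $\hat\alpha$ lies in $M\otimes1$ and is central there.
So $\IR^2$ acts ergodically on $Z$.
Write $z\in Z$ as $\int z(T)\otimes\lambda_T\,dT$, where $z(T)$ is an $M$-valued tempered distribution.
Put $K_z(t,T):=\alpha_t(z(T))$.
The Fourier transform of $K_z$ in $t$ is a distribution in $(r,T)$, and its support is the joint Arveson spectrum of $z$.

For smooth $y\in M$, the relation $\tilde yz=z\tilde y$ says that $yz(T)=z(T)\alpha_{-T}(y)$.
Taking for $y$ the values of $K_{z'}$ on test functions, we get
\[K_{z'}(t',T')K_z(t,T)=K_z(t,T)K_{z'}(t'-T,T')\quad\text{for }z,z'\in Z.\]
Use this identity twice, the second time with $z$ and $z'$ exchanged.
It shows that $L(t,T,t',T'):=K_z(t,T)K_{z'}(t',T')$ satisfies
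\[L(t,T,t',T')=L(t-T',T,t'-T,T').\]
Hence the Fourier transform of $L$ in $(t,t')$ is supported in the set where $rT'+r'T\in2\pi\IZ$.

Suppose that two points $(r,T)$, $(r',T')$ of the spectrum of $Z$ have $rT'+r'T\notin2\pi\IZ$.
Choose bounded open neighborhoods $O$, $O'$ on whose product this remains true.
If $z,z'$ have compact spectra in $O,O'$, then $L=0$.
Regard $z$ and $z'$ as $M$-valued functions on the dual group. They are norm-continuous, and $z(q)z'(q')=0$ for all $q,q'$.
In particular $zz'=0$.
The join of the right supports of all such $z$ is a nonzero invariant projection of $Z$, so it is $1$.
Thus all such $z'$ vanish, a contradiction.

So the form $rT'+r'T$ takes values in $2\pi\IZ$ on the closed subgroup $\Lambda$ generated by the spectrum.
If $\Lambda$ is not discrete, then it contains a line which is orthogonal to $\Lambda$ for this form.
This line is isotropic, hence a coordinate axis, and it equals $\Lambda$.
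Finally, $G$ is the annihilator of $\Lambda$ for the pairing $e^{i(rt-Tp)}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:ideal}]
We may assume that $N$ is separable.
It suffices to show that the kernel of each irreducible representation $\rho$ is induced from an ideal of $N$.
Indeed, all ideals are then invariant under the dual flow, hence induced.

Let $\rho$ act on $\cH$, and put $U_t:=\rho(\lambda_t)$ and $M:=\rho(A)''$.
Replace $N$ by a separable, weakly dense, invariant \Cs-subalgebra of $M'$ which contains $\rho(N)$ and on which $\Ad U$ is continuous.
We must show that $\rho$ is now faithful.
By irreducibility, $\alpha$ is ergodic on the center of $M$.

\emph{Step 1: $\rho$ is faithful on $N\rtimes\IR$.}
Fix $p\in\IR$ and $\ep>0$.
Since $A\rtimes\IR$ is simple, the unitary group in the GNS representation of any invariant state has spectrum $\IR$.
So for each invariant state there is a smooth $x\in A$ such that the state is strictly positive on
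\[Q(x):=\ep^2\ip{x,x}-\ip{\delta x-ipx,\delta x-ipx}.\]
By the minimax theorem, a single row $x$ works for all invariant states.
For large $L$, the row $z=((2L)^{-1/2}\alpha_t(x))_{|t|\le L}$ then satisfies $Q(z)\ge c$, with $c>0$ independent of $L$.
Also $\delta(\ip{z,z})\to0$ as $L\to\infty$.
So $y:=z\ip{z,z}^{-1/2}$ satisfies $\ip{y,y}=1$ and $\|\delta y-ipy\|\le2\ep$ for large $L$.

For $c\in N\rtimes\IR$, the operator $\sum_ky_k^\ast\rho(c)y_k$ tends to $\rho(\hat\nu_p(c))$ as $\ep\to0$.
Hence the kernel of $\rho$ on $N\rtimes\IR$ is invariant under the dual flow, and so it is zero.

\emph{Step 2.}
By Step 1 and Arveson's theorem, the regular representation $n\mapsto n\otimes1$, $U_t\mapsto U_t\otimes\lambda_t$ of $N\rtimes\IR$ extends to a unital completely positive map $\Theta_0\colon\IB(\cH)\to\IB(L^2(\IR,\cH))$.
Both $N$ and the $U_t$ lie in its multiplicative domain.
As $N'=M$, we get $\Theta_0(M)\subset M\vt\IB(L^2(\IR))$.

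The algebra $P$ is generated by a representation of $A\rtimes\IR$, so it is injective and hence hyperfinite \cite{Con}.
Thus there is a conditional expectation $E$ onto $P'$ which is a limit of averages over unitaries of $P$.
Put $\Theta:=E\circ\Theta_0$.
Since $P$ commutes with $N\otimes1$ and with $U_t\otimes\lambda_t$, the map $\Theta$ agrees with $\Theta_0$ on $N\rtimes\IR$.
Moreover $\Theta$ maps $M$ equivariantly into $Z$.

For $(t,p)$ in the group $G$ of Lemma \ref{Lem:res}, a check on the elements $an\lambda_s$ gives
\[\Theta\circ\rho\circ\Gamma_{t,p}=\Ad(1\otimes m_p)\circ\Theta\circ\rho.\]
So the largest ideal $I$ contained in $\ker(\Theta\circ\rho)$ is $\Gamma_G$-invariant.
It meets $N\rtimes\IR$ trivially and contains $\ker\rho$.
By Lemmas \ref{Lem:inv} and \ref{Lem:res}, $I=0$.
\end{proof}

We will use Theorem \ref{Thm:ideal} in the following form.

\begin{Thm}\label{Thm:W}
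Let $\nu$ be a flow on a separable \Cs-algebra $D$.
Let $E,F$ be $A$-$D$-correspondences, with $F$ full.
Given $\zeta_1,\dots,\zeta_n\in E$, a finite set $\fF\subset A$, and $T,\ep>0$, there are $m$ and $\eta_1,\dots,\eta_n\in F^{\oplus m}$ with
\[\|\ip{\eta_i,aV_t\eta_j}-\ip{\zeta_i,aV_t\zeta_j}\|<\ep\quad\text{for all }i,j,\ a\in\fF,\ |t|\le T.\]
\end{Thm}
\begin{proof}
Passing to $M_n(D)$, we may assume $n=1$. Put $\kappa_\eta(a,t):=\ip{\eta,aV_t\eta}$.
We make two reductions.

Let $g$ be a continuous probability density supported so close to $0$ that $V_t\zeta$ is near $\zeta$ on its support.
The orbit of $V_g\eta$ has a modulus of continuity depending only on $g$ and $\|\eta\|$, and
\[\|V_g\eta-\eta\|^2\le\Big\|\nu_g(\kappa_\eta(1,0))+\kappa_\eta(1,0)-2\re\int g(t)\kappa_\eta(1,t)\,dt\Big\|.\]
So it suffices to approximate finitely many elements $\int\kappa_\zeta(a_j,t)\,d\mu_j(t)$, where $a_j\in\fF\cup\{1\}$ and each $\mu_j$ is a point mass or $g\,dt$.

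Let $f$ be another such density. The vector $\eta':=(f(s)^{1/2}V_s\eta)_s$ satisfies
\[\|\kappa_{\eta'}(a,t)-\nu_f(\kappa_\eta(a,t))\|\le\sup_{f(s)\neq0}\|\alpha_s(a)-a\|\,\|\nu_f(\kappa_\eta(1,0))\|.\]
So it suffices to approximate $(L_j(\zeta))_j$, where $L_j(\eta):=\nu_f(\int\kappa_\eta(a_j,t)\,d\mu_j(t))$.

The tuples $(L_j(\eta))_j$, for $\eta$ in finite multiples of $F$, form a convex cone.
Let $\omega_j\in D^\ast$ satisfy $\re\sum_j\omega_j(L_j(\eta))\ge0$ for all $\eta\in F$.
By the Hahn--Banach theorem, it is enough to prove the same inequality for $\zeta$.
Write $\omega_j=\ip{\Omega_0,\pi_0(\,\cdot\,)n_j\Omega_0}$, with a cyclic representation $(\pi_0,\cH_0,\Omega_0)$ and $n_j\in\pi_0(D)'$.
On $\cH:=L^2(\IR,\cH_0)$, put
\[(\pi(d)\xi)(s):=\pi_0(\nu_s(d))\xi(s),\qquad(U_t\xi)(s):=\xi(s+t).\]
Let $N$ be the part of $\pi(D)'$ on which $\Ad U$ is norm-continuous. It contains the multiplication operators $fn_j$.
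The algebra $C=(A\otimes N)\rtimes\IR$ has natural representations $\rho_F$ on $F\otimes_D\cH$ and $\rho_E$ on $E\otimes_D\cH$.

Let $c$ be the multiplier $\sum_j(a_j\otimes fn_j)\int\lambda_t\,d\mu_j(t)$ of $C$.
Let $\Omega:=1_K\otimes\Omega_0$ for a sufficiently long interval $K$. Then
\[\sum_j\omega_j(L_j(\eta))=\ip{\eta\otimes\Omega,\rho_F(c)(\eta\otimes\Omega)},\]
and likewise for $\zeta$ and $\rho_E$.
Let $e\in\pi(D)'$ be the projection onto $\overline{\pi(D)\Omega}$.
The vectors $\eta\otimes\Omega$ are dense in the range of $1\otimes e$, so $\re(e\rho_F(c)e)\ge0$.

Since $F$ is full, $\rho_F$ is faithful by Theorem \ref{Thm:ideal}.
Extend $\rho_E\circ\rho_F^{-1}$ to a completely positive contraction $\Theta$ on all operators.
It is multiplicative on the multipliers of $C$.
Let $n\in\pi(D)'$ and $k\in C_c(\IR)$.
There is a smoothing $n'\in N$ of $n$ with $k(H)nk(H)=k(H)n'k(H)$ in both representations.
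Hence $\Theta(1\otimes n)=1\otimes n$, and $e$ lies in the multiplicative domain of $\Theta$.
Thus $\re(e\rho_E(c)e)\ge0$. Evaluating at $\zeta\otimes\Omega$ finishes the proof.
\end{proof}

\section{Averaging by slowly varying rows}\label{section:avg}
Let $\gamma$ be a modular flow on $B$, with KMS state $\varphi$.
The goal of this section is the following norm version of (V2).

\begin{Thm}\label{Thm:Dix}
For a finite set $\fF\subset B$, $b\in B_+$, and $\ep>0$, there is a smooth row $y$ in $B$ with
\[\|\delta y\|\le\ep,\qquad\|\ip{y,ay}-\varphi(a)\|\le\ep\ \text{ for }a\in\fF,\qquad\|R_y(b)\|\le\varphi(b)+\ep.\]
\end{Thm}

We first show that elements of small KMS measure can be spread thinly by slowly varying rows.

\begin{Lem}\label{Lem:proj}
Let $p,q\in B$ be invariant projections with $n\varphi(q)<\varphi(p)$, where $n\ge1$ is an integer.
For every $\ep>0$, there is a smooth row $y$ in $pBq$ with $\|\delta y\|\le\ep$, $\|\ip{y,y}-q\|\le\ep$, and $\|R_y(1)\|\le3/n$.
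\end{Lem}
\begin{proof}
Choose smooth functions $0\le g\le g_1\le1$ supported in $(-\ep/4,\ep/4)$, with $g\neq 0$, $g_1g=g$, and $\int g_1^2\le2\int g^2$.
The algebra $B\rtimes\IR$ is simple, nuclear, and $\cZ$-stable, so it has strict comparison \cite{Ror}.
By \eqref{eq:trace}, the sum of $n$ copies of $qg(H)^2$ is Cuntz subequivalent to $pg(H)^2$.
Hence, for any $\eta>0$, there are $Y_1,\dots,Y_n$ in $pg_1(H)C_c(\IR,B)g_1(H)q$ with
\[\pm(Y_j^\ast Y_j-qg(H)^2)\le\eta g_1(H)^2,\qquad\sum_jY_jY_j^\ast\le(1+\eta)g_1(H)^2.\]

Write $Y_j=\int y_j(s)\lambda_s\,ds$.
The functions $y_j$ decay rapidly, and their values have Arveson spectrum in $[-\ep/2,\ep/2]$.
Apply the positive map $\int b(s)\lambda_s\,ds\mapsto b(0)$. With $c:=(2\pi)^{-1}\int g^2$, we obtain
\[\Big\|\int\gamma_{-s}(y_j(s)^\ast y_j(s))\,ds-cq\Big\|\le2c\eta,\qquad\sum_j\int y_j(s)y_j(s)^\ast\,ds\le2c(1+\eta).\]
Let $y$ be the row of all $(2Lnc)^{-1/2}\gamma_r(y_j(s))$, indexed by $j$, $s$, and $|r|\le L$.
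As $L\to\infty$, the average over $r$ makes $\gamma_{-s}$ irrelevant in the first estimate.
So for small $\eta$ and large $L$, the row $y$ satisfies the last two inequalities of the lemma and $\|y\|\le2$.
The bound on $\delta y$ is Bernstein's inequality.
\end{proof}

Fix a smooth function $f_0\colon[0,1]\to[0,1]$ which vanishes on $[0,1/2]$ and has $f_0(1)=1$.

\begin{Lem}\label{Lem:small}
For every $\ep>0$ there is $\eta>0$ with the following property.
If $k\in B$ is a smooth positive contraction with $\|\delta k\|\le\eta$ and $\varphi(k)\le\eta$, then there is a smooth row $y$ with
\[\|\delta y\|\le\ep,\qquad\|\ip{y,y}-f_0(k)^2\|\le\ep,\qquad\|R_y(1)\|\le\ep.\]
\end{Lem}
\begin{proof}
The letter $K$ stands for absolute constants.
Put $e:=f_0(k)$, so that $\|\delta e\|\le K\eta$.
Since $B$ has real rank zero, Brown's interpolation theorem \cite{Bro} gives a projection $q_0\le4k$ with $q_0e=e$.
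Let $\chi$ be a fixed smooth probability density on $[-1,1]$, and put $q_r:=\int\chi(t)\gamma_{rt}(q_0)\,dt$.
Choose $0<r\le1$ so small that $\|q_r-q_0\|\le1/8$.
Then $\|\delta q_r\|\le K/r$.
Since $(1-\gamma_t(q_0))\gamma_t(e)=0$, we also have $\|(1-q_r)e\|\le r\|\delta e\|$.
Thus the smooth projection $q:=1_{[1/2,\infty)}(q_r)$ satisfies
\begin{equation}\label{eq:q}
\|\delta q\|\le K/r,\qquad\|(1-q)e\|\le Kr\eta,\qquad\varphi(q)\le8\eta.
\end{equation}

Put $h:=i[\delta q,q]$ and $H':=H+h$. Then $q$ commutes with $H'$, and $qhq=0$.
The norm of $h$ may be large, but we claim that $\varphi^h(q)\le\varphi(q)$.
We work in $\pi_\tau(B\rtimes\IR)''$, and write $H_-$ for the negative part of $H$.
The projection $q^{(l)}:=q1_{[-l,0]}(H')$ has finite trace and range in the domain of $H$. Hence
\[\tau(q^{(l)}H'_-)=-\tau(q^{(l)}Hq^{(l)})\le\tau(q^{(l)}H_-q^{(l)})\le\tau(H_-^{1/2}qH_-^{1/2}).\]
By \eqref{eq:trace} and $\int_{-\infty}^0|p|e^p\,dp=1$, the right side is $\varphi(q)$ and the left side tends to $\varphi^h(q)$.
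This proves the claim.

Apply Lemma \ref{Lem:proj} to $M_2(B)$, with the flow implemented by $H\oplus H'$ and the projections $1\oplus0$ and $0\oplus q$.
If $\eta$ is small, we get a row $x$ in $Bq$ for which $\delta x-ixh$, $\ip{x,x}-q$, and $R_x(1)$ are small.
Put $y:=xe$. Since $iqh=(\delta q)(1-q)$, we have
\[\delta y=(\delta x-ixh)e+x(\delta q)(1-q)e+x\,\delta e.\]
By \eqref{eq:q}, the last two terms have norm at most $K\eta$, whatever $r$ is.
Also $\ip{y,y}$ is close to $eqe$ and so to $e^2$, and $R_y(1)\le R_x(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Dix}]
We may assume $1\in\fF$. For a smooth row $y$, put
\[\Phi(y):=\big((\ip{y,ay})_{a\in\fF},\ \ip{\delta y,\delta y},\ R_y(b)\big).\]
Let $\cC$ be the convex cone of all $\Phi(y)+(0,c,c')$ with $c,c'\in B_+$.
Put $v:=((\varphi(a))_a,\ep^2,\varphi(b))$.

\emph{Claim.} Let $\pi$ be a covariant representation on a separable Hilbert space which contains $\pi_\varphi$. Then $v$ lies in the $\sigma$-weak closure of $\pi(\cC)$.

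Let $z\in\pi(B)''$ be the central projection with $z\pi(B)''=M$. It is invariant.
We treat $z$ and $1-z$ separately and add the results.

For $z$, apply (V2) repeatedly.
We get a random unitary $u\in M$, with finitely many values, each almost commuting with $\varphi$, such that the mean of $u^\ast au$ is $\ast$-strongly close to $\varphi(a)$ for all $a\in\fF\cup\{b\}$.
Replace $u$ by $u_1u_2^\ast$ for two independent copies $u_1,u_2$.
This keeps these properties and makes the distribution invariant under adjoints.
So the mean of $ubu^\ast$ is close to $\varphi(b)$ as well.

Fix a smooth probability density $g$ with $\|g'\|_1\le\ep$.
Form a row from the elements $\gamma_g(u)$, weighted by the square roots of their probabilities.
Its derivative has norm at most $\ep$.
By (V4), $\gamma_g(u)-u$ is $\ast$-strongly small if $u$ commutes well enough with $\varphi$.
By the Kaplansky density theorem, this row and its derivative are bounded $\ast$-strong limits of rows in $B$ and their derivatives.
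So $zv$ lies in the closure of $\pi(\cC)$.

For $1-z$, apply Theorem \ref{Thm:W} with $F=B$ and $E=\cH_\varphi\otimes B$, where $\cH_\varphi$ is the GNS space.
After smoothing, we get a row $x$ with $\delta x$ small and $\ip{x,ax}$ close to $\varphi(a)$ for $a\in\fF$.
Next choose positive contractions $k_n\in B$ with $\pi(k_n)\to1-z$ strongly.
Then $\varphi(k_n)\to0$.
As $z$ is invariant, smoothing with a fixed wide kernel makes $\|\delta k_n\|$ as small as we like and does not change the limit.
Lemma \ref{Lem:small} gives rows $y^{(n)}$ with $\ip{y^{(n)},y^{(n)}}$ close to $f_0(k_n)^2$, and with $\delta y^{(n)}$ and $R_{y^{(n)}}(1)$ small compared with $\|R_x(1)\|^{-1}$.
Then $\Phi(xy^{(n)})$ is close in norm to $((\varphi(a)f_0(k_n)^2)_a,0,0)$.
Since $\pi(f_0(k_n))\to1-z$ strongly, $(1-z)v$ lies in the closure of $\pi(\cC)$.
The claim follows.

Let $f$ be a continuous probability density with compact support.
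Any finitely many functionals of the form $\omega\circ\gamma_f$ are normal in a representation as in the claim.
By the Hahn--Banach theorem, $v=\gamma_f(v)$ lies in the norm closure of $\gamma_f(\cC)$.
We use this with $b+\ep$ in place of $b$.
We take $f$ so concentrated that $\|\gamma_s(a)-a\|\le\ep$ for $a\in\fF\cup\{b\}$ and $s$ in its support.
If $\gamma_f(\Phi(y)+(0,c,c'))$ is close to $v$, then the row $(f(s)^{1/2}\gamma_s(y))_s$ satisfies the required estimates with $3\ep$ in place of $\ep$.
\end{proof}

\section{An absorption theorem for the null ideal}\label{section:abs}
From now on $(A,\alpha)$ and $(B,\gamma)$ are modular, and $\fB$, $J$ are as in Section \ref{subsection:seq}.

\begin{Thm}\label{Thm:abs}
Let $(\psi,u)$ be a morphism of size $1$ from $(A,\alpha)$ to $\fB$.
Equip $M_k(\fB)$ with the flow $\gamma^u$.
Let $J_0\subset M_k(J)$ be a separable invariant \Cs-subalgebra, and let $E$ be an $A$-$J_0$-correspondence.
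Then there is an equivariant linear map $S\colon E\to M_k(J)$ with
\[S(\xi)^\ast S(\eta)=\ip{\xi,\eta},\qquad S(a\xi)=\psi(a)S(\xi),\qquad J_0S(E)=0.\]
\end{Thm}

The next lemma replaces a thinly spread row by a single element.

\begin{Lem}\label{Lem:single}
Let $w_1,\dots,w_n$ be rows in $B$ with a common index set.
Assume that $\|w_i\|\le r$ and $\|R_{w_i}(1)\|\le\eta^2$, where $0<\eta\le r$.
For a finite set $\fF$ of contractions in $B$ and $T>0$, there are $s_1,\dots,s_n\in B$ with
\[\|s_i^\ast a\gamma_t(s_j)-\ip{w_i,a\gamma_t(w_j)}\|\le6r\eta\quad\text{for all }i,j,\ a\in\fF,\ |t|\le T.\]
\end{Lem}
\begin{proof}
Write $w_i=(w_{k,i})_k$.
Let $c_{k,1},c_{k,2}$ be free circular elements on a full Fock space.
Each is the sum of a creation operator and an annihilation operator, and all the underlying vectors are orthonormal.
Consider the $1\times2$ matrices
\[\sigma_i:=\sum_kw_{k,i}\otimes(c_{k,1},c_{k,2}).\]
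The creation parts alone give exactly $\ip{w_i,a\gamma_t(w_j)}\otimes1_2$ in $\sigma_i^\ast a\gamma_t(\sigma_j)$.
The annihilation parts have norm at most $\sqrt2\eta$. Hence
\[\|\sigma_i^\ast a\gamma_t(\sigma_j)-\ip{w_i,a\gamma_t(w_j)}\otimes1_2\|\le5r\eta.\]

By \cite{HT}, the unital \Cs-algebra generated by the circular elements embeds unitally into $\prod_mM_m/\bigoplus_mM_m$.
Since $B$ is nuclear, we may replace these elements by matrices in some $M_m$, at an arbitrarily small cost in the estimate.
Then $\sigma_i$ is an $m\times2m$ matrix over $B$.

There are $h_1,\dots,h_m,g_1,\dots,g_{2m}\in\cZ$ with $h_k^\ast h_{k'}g_l=\delta_{k,k'}g_l$ and $\sum_lg_l^\ast g_l=1$.
Indeed, take an order zero map $\Psi\colon M_m\to\cZ$ for which $(\Psi(e_{11})-1/2)_+$ has rank greater than $1/(2m)$.
Strict comparison gives the $g_l$ in the closed right ideal generated by this element, and functional calculus of $\Psi$ gives the $h_k$.
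Put
\[s_i:=\sum_{k,l}(\sigma_i)_{kl}\otimes h_kg_l\in B\otimes\cZ.\]
Then $s_i^\ast a\gamma_t(s_j)$ is the image of $\sigma_i^\ast a\gamma_t(\sigma_j)$ under the unital completely positive $B$-bimodule map $(b_{ll'})\mapsto\sum b_{ll'}\otimes g_l^\ast g_{l'}$.
So the estimate holds in $B\otimes\cZ$.
By $\cZ$-stability, $\iota$ extends to an equivariant $\ast$-homomorphism $B\otimes\cZ\to\fB$.
Far coordinates of the images of the $s_i$ have the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:abs}]
Replace $B$ by $M_k(B)$.
We write $\gamma$ for $\gamma^u$, and assume that it acts on the $n$th coordinate by a modular flow $\gamma^{h_n}$ fixing $q_n$, where $\psi(1)=q=(q_n)$.
Let $\varphi_n$ be the KMS state of $\gamma^{h_n}$. The numbers $\varphi_n(q_n)$ are eventually bounded below.

Let $e$ be a strictly positive contraction in $J_0$, and let $(\zeta_i)$ be a dense sequence in $E$.
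It suffices to find $s_i\in q\fB$ with
\begin{equation}\label{eq:s}
s_i^\ast\psi(a)\gamma_t(s_j)=\ip{\zeta_i,aV_t\zeta_j},\qquad s_i^\ast es_i=0
\end{equation}
for all $a,t,i,j$.
Indeed $s_i^\ast s_i\in J$, and $\zeta_i\mapsto s_i$ then extends to the desired map.
By a diagonal argument, it suffices to solve \eqref{eq:s} within $\ep$, for finitely many $a,i,j$ and uniformly for $|t|\le T$.
(The diagonal solution has a continuous orbit by \eqref{eq:s}, so it belongs to $\fB$.)

Let $(\cH,U)$ be the infinite multiple of a separable covariant representation of $A$.
Theorem \ref{Thm:W}, with $F=\cH\otimes J_0$, gives finitely many $\xi_\mu\in\cH$ and $d_{\mu,i}\in J_0$ with
\[\ip{\zeta_i,aV_t\zeta_j}\approx\sum_{\mu,\mu'}\ip{\xi_\mu,aU_t\xi_{\mu'}}\,d_{\mu,i}^\ast\gamma_t(d_{\mu',j}).\]
Now apply the same theorem to the correspondences $\cH\otimes A$ and $A$.
It gives rows $x_\mu$ in $A$ for which $\ip{x_\mu,a\alpha_t(x_{\mu'})}$ is as close to the scalar $\ip{\xi_\mu,aU_t\xi_{\mu'}}$ as we like.
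Put
\[e':=\sum_\mu\ip{\psi(x_\mu),e\psi(x_\mu)}\in J,\qquad b:=\sum_{\mu,i}d_{\mu,i}d_{\mu,i}^\ast\in J.\]

Choose representing sequences for all these elements, with $e'_n,b_n\ge0$.
Then $\varphi_n(e'_n)\to0$ and $\varphi_n(b_n)\to0$.
Apply Theorem \ref{Thm:Dix} in the $n$th coordinate, with $\fF=\{1,q_n,e_n'\}$, the element $b_n$, and tolerance $1/n$.
Call the resulting row $y^{(n)}$, and put
\[w_i^{(n)}:=\varphi_n(q_n)^{-1/2}\sum_\mu\psi(x_\mu)_n\,y^{(n)}\,(d_{\mu,i})_n.\]
These rows are bounded, and they have three properties as $n\to\infty$.
\begin{itemize}
\item Since $\ip{y^{(n)},q_n\gamma^{h_n}_t(y^{(n)})}-\varphi_n(q_n)\to0$ locally uniformly in $t$, the inner products $\ip{w_i^{(n)},\psi(a)_n\gamma_t^{h_n}(w_j^{(n)})}$ eventually approximate the right side of the first equation in \eqref{eq:s}.
\item Since $\ip{y^{(n)},e'_ny^{(n)}}\to0$, we have $\ip{w_i^{(n)},e_nw_i^{(n)}}\to0$.
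\item Since $R_{y^{(n)}}(b_n)\to0$ and the rows $x_\mu$ are fixed, we have $R_{w_i^{(n)}}(1)\to0$.
\end{itemize}
By the third property, Lemma \ref{Lem:single} replaces the rows $w_i^{(n)}$ by single elements, with an error tending to $0$.
We include $1$, $q_n$, and $e_n$ among the test elements of that lemma.
The resulting sequences lie in $q\fB$ and give the approximate solution.
\end{proof}

\section{Classification of morphisms}
We first study the quotient $\fB/J$.

\begin{Lem}\label{Lem:KKJ}
The inclusion induces a bijection $\KK(A,J)\to\KK(A,\fB)$.
\end{Lem}
\begin{proof}
We show that every separable subalgebra $D\subset\fB/J$ commutes with a unital copy of $\cO_2$.
Then the inclusion of $D$ factors through the KK-contractible algebra $D\otimes\cO_2$.
So $\KK^\ast(A,\fB/J)=0$, and the six-term exact sequence applies.

Let $(M_0,\varphi_0)$ be the factor and the state associated with Example \ref{Exm:KK}.
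By (V1) and (V3), for each $n$ there is a decomposition of $M$ as an infinite tensor product of copies of $(M_0,\varphi_0)$ whose product state is within $1/n$ of $\varphi$.
Choose representatives of a dense sequence in $D$.
Take the two generators of $\cO_2$ in a tensor factor so far out that they almost commute, $\ast$-strongly, with the $n$th coordinates of the first $n$ representatives.
By (V4), these generators define elements of $\fB/J$.
They satisfy the Cuntz relations and commute with $D$.
\end{proof}

\begin{Lem}\label{Lem:modJ}
Any two morphisms $(\psi_0,u^0)$, $(\psi_1,u^1)$ of size $1$ are equivalent modulo $J$.
This also holds with $\IC$ in place of $A$.
\end{Lem}
\begin{proof}
Place the morphisms in orthogonal corners of one matrix algebra, with the cocycle $u:=u^0\oplus u^1$.
Fix a free ultrafilter $\omega$, and put $q_i:=\psi_i(1)$.
Let $\varphi_A$ be the KMS state of $\alpha$, and let $M_A$ be its factor.
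The functional $\varphi^u_\omega\circ\psi_i$ is a KMS state, so it equals $\varphi_A$.
Hence $\psi_i$ extends to a normal embedding $\vartheta_i\colon M_A\to q_iM_k(M^\omega)q_i$.
Its range is invariant under the modular group, so there is a $\varphi_\omega^u$-preserving conditional expectation $E_i$ onto it.

Let $\fF\subset A$ be finite and let $\ep>0$.
By (V1) and (V3), $M_A$ is an infinite tensor product of matrix algebras with a faithful product state $\varphi'$ within $\ep$ of $\varphi_A$.
Choose a finite tensor factor $N$, with matrix units $e_{jl}$, which $\ast$-strongly almost contains $\fF$.
The state $\varphi'_i:=\varphi'\circ\vartheta_i^{-1}\circ E_i$ is the product of its restrictions to $\vartheta_i(N)$ and to the relative commutant.
By (V3), there is a partial isometry $v_1$ from $\vartheta_0(e_{11})$ to $\vartheta_1(e_{11})$ which almost carries the restriction of $\varphi_0'$ to that of $\varphi_1'$.
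Put
\[v:=\sum_j\vartheta_1(e_{j1})v_1\vartheta_0(e_{1j}).\]
This is a partial isometry from $q_0$ to $q_1$ which intertwines the two copies of $N$, and we can arrange $\|v\varphi^u_\omega-\varphi_\omega^uv\|\le3\ep$.
It therefore almost intertwines $\psi_0$ and $\psi_1$ on $\fF$, $\ast$-strongly.

This holds for every $\omega$, $\fF$, and $\ep$.
So there is a sequence of contractions in $M_k(M)$ satisfying all these relations asymptotically.
By (V4), it defines a $\gamma^u$-invariant partial isometry in $M_k(\fB/J)$, which is the desired equivalence.
For $A=\IC$, take $N=\IC$.
\end{proof}

\begin{Thm}\label{Thm:uniq}
Two morphisms of size $1$ with the same class in $\KK(A,\fB)$ are equivalent.
\end{Thm}
\begin{proof}
Keep the notation of the last proof, and use the flow $\gamma^u$.
Let $v\in M_k(\fB/J)$ be the equivalence found there.
The invariant self-adjoint unitary $v+v^\ast+1-q_0-q_1$ is an exponential, so it lifts to an invariant unitary.
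After conjugating, we may assume that $\psi_0$ and $\psi_1$ are equivariant for the same flow and agree modulo $J$.

Choose a separable invariant subalgebra $J_0\subset M_k(J)$ which contains $(\psi_0-\psi_1)(A)$ and satisfies $\psi_0(A)J_0\subset J_0$.
By Lemma \ref{Lem:KKJ}, we may take it so large that the pair $(\psi_0,\psi_1)$ has class $0$ in $\KK(A,J_0)$.
By (K1), its equivariant class vanishes as well.
Let $\theta$ and $W_n$ be as in (K2), and put $E:=\theta(1)\ell^2(J_0)$.
Let $\Psi_i:=\psi_i\oplus\theta$ act on $J_0\oplus E$. Then
\[W_n':=\Psi_1(1)W_n\Psi_0(1)=\Psi_0(1)+k_n\quad\text{with }k_n\in\IK(J_0\oplus E).\]
The operators $W'_n$ satisfy asymptotically the relations of an equivalence between $\Psi_0$ and $\Psi_1$.

Apply Theorem \ref{Thm:abs} to $\psi_0$ and $E$, and put $S'(x,\xi):=x+S(\xi)$.
Since $J_0S(E)=0$, the map $S'\colon J_0\oplus E\to M_k(J)$ preserves inner products.
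It induces an equivariant $\ast$-homomorphism $\rho\colon\IK(J_0\oplus E)\to M_k(J)$, which sends the rank one operator of $\xi,\eta$ to $S'(\xi)S'(\eta)^\ast$.
It satisfies
\[\rho(\Psi_0(a)k)=\psi_0(a)\rho(k),\qquad\rho(\Psi_1(a)-\Psi_0(a))=\psi_1(a)-\psi_0(a).\]
Put $w_n:=\psi_0(1)+\rho(k_n)$.
In each relation of an equivalence between $\psi_0$ and $\psi_1$, the error for $w_n$ is the image under $\rho$ of the corresponding error for $W_n'$, which is compact.
So all errors tend to $0$.
A diagonal argument gives an exact equivalence.
\end{proof}

\begin{Thm}\label{Thm:range}
Suppose that there is a morphism of size $1$ from $(A,\alpha)$ to $\fB$.
Then every element of $\KK(A,\fB)$ is the class of such a morphism.
\end{Thm}
\begin{proof}
Let $(\psi,u)$ be the given morphism, and use the flow $\gamma^u$.
Let $x\in\KK(A,\fB)$.
By Lemma \ref{Lem:KKJ}, $x-[\psi]$ comes from $\KK(A,J_0)$ for a separable invariant subalgebra $J_0\subset M_k(J)$.
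By (K1), represent it as the formal difference $(\theta_1,v^1)-(\theta_0,v^0)$ on $E:=\ell^2(J_0)$.
Give $E$ the flow defined by $v^0$.
Put $E_1:=\theta_0(1)E$ and $E_0:=(1-\theta_0(1))E$.

The invariant cyclic vector embeds $E_0$ equivariantly in the correspondence $\cH_{\varphi_A}\otimes E_0$.
Apply Theorem \ref{Thm:abs} to $E_1$ and to this correspondence.
Together the two maps give an equivariant map $S\colon E\to M_{2,1}(M_k(J))$ which preserves inner products and intertwines $\theta_0$ with $\psi\oplus0$.
Let $\rho\colon\IK(E)\to M_{2k}(J)$ be the induced $\ast$-homomorphism, and define
\[\psi'(a):=(\psi(a)\oplus0)+\rho(\theta_1(a)-\theta_0(a)),\qquad u'_t:=\big(1+\rho(v^1_t(v_t^0)^\ast-1)\big)(u_t\oplus u_t).\]
Then $(\psi',u')$ is a morphism.
It agrees with $(\psi\oplus0,u\oplus u)$ modulo $J$, so it has size $1$.
Since $S$ preserves inner products, $\rho$ has the same KK-class as the inclusion of $J_0$.
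Hence $[\psi']-[\psi]=x-[\psi]$.
\end{proof}

\section{Classification of modular flows and of trace-scaling flows}
It remains to produce one morphism between any two modular flows.
We obtain it from the KK-contractible case.

\begin{Prop}\label{Prop:Rok}
Let $\alpha$ be a modular flow on $A$, and let $T\in\IR$.
There are unitaries $v_n\in A$ with $\Ad v_n\to\alpha_T$ pointwise and $\alpha_t(v_n)-v_n\to0$ locally uniformly in $t$.
The dual flow $\hat\alpha$ has the Rokhlin property.
\end{Prop}
\begin{proof}
The morphisms $(\iota,1)$ and $(\iota\circ\alpha_T,1)$ have size $1$, and $\alpha_T$ is homotopic to the identity.
Theorem \ref{Thm:uniq} gives the $v_n$.
The unitary multipliers $v_n^\ast\lambda_T$ asymptotically commute with $A\rtimes\IR$, and $\hat\alpha_p(v_n^\ast\lambda_T)=e^{ipT}v_n^\ast\lambda_T$.
Multiply them by an asymptotically $\hat\alpha$-invariant approximate unit $g(H/n)$.
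This gives a unitary eigenvector with eigenvalue $T$ in the central sequence algebra.
\end{proof}

\begin{Lem}\label{Lem:tensor}
The tensor product of modular flows $(A,\alpha)$ and $(B,\gamma)$ is modular.
\end{Lem}
\begin{proof}
The algebra $C:=(A\otimes B)\rtimes\IR$ is simple by Theorem \ref{Thm:ideal}.
The product KMS state gives a tracial weight on it.
Let $\tau'$ be any tracial weight.
By Proposition \ref{Prop:Rok}, $\alpha_t\otimes\id$ is approximately inner on $C$.
So it preserves $\tau'$, and therefore so does $\id\otimes\gamma_t$.

For $b\in B_+$, consider the weight $c\mapsto\tau'(b^{1/2}cb^{1/2})$ on $A\rtimes\IR$.
It is invariant under conjugation by the unitaries of $A$.
Since $\id\otimes\gamma_t$ fixes $A\rtimes\IR$ and preserves $\tau'$, it is also invariant under conjugation by $\lambda_t$.
So it is a multiple of the tracial weight of $A\rtimes\IR$.
The multiple is determined by the numbers $\tau'(b^{1/2}g(H)^2b^{1/2})$, and hence by the restriction of $\tau'$ to $B\rtimes\IR$.
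That restriction is unique up to a scalar.
The products $bc$ span a dense subspace of $C$, and $\tau'$ is bounded on each $g(H)Cg(H)$ with $g\in C_c(\IR)$.
So $\tau'$ is unique up to a scalar.
\end{proof}

\begin{Prop}\label{Prop:exist}
For any modular flows $(A,\alpha)$ and $(B,\gamma)$, there is a morphism of size $1$ from $(A,\alpha)$ to $\fB$.
\end{Prop}
\begin{proof}
Let $(\cO,\mu)$ be as in Example \ref{Exm:KK}.
The flows $\mu$ and $\alpha\otimes\mu$ are modular and act on KK-contractible algebras.
Their stabilized cores are KK-contractible by the Connes--Thom isomorphism \cite{FS}.
They are also simple, nuclear, and $\cZ$-stable, with a unique tracial weight up to scalars.
By \cite{CE} and \cite{EGLN}, both are isomorphic to $\cW\otimes\IK$.

The two dual flows have the Rokhlin property by Proposition \ref{Prop:Rok}, and they scale the trace at the same rate.
Theorem C of \cite{Sz3} says that Rokhlin flows on $\cW\otimes\IK$ with the same action on traces are cocycle conjugate.
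By Takai duality, $\alpha\otimes\mu$ and $\mu$ are equivariantly Morita equivalent.
Restricting to $A\otimes1$, we obtain a nonzero cocycle morphism from $(A,\alpha)$ to a matrix algebra over $(\cO,\mu)$.

We next map $(\cO,\mu)$ into $\fB$.
Theorem \ref{Thm:range}, applied to $(\iota,1)$, gives a morphism $X=(\psi,u)$ from $(B,\gamma)$ to $\fB$ of size $1$ and class $0$.
The direct sum of $(\psi,e^{ip_1t}u_t)$ and $(\psi,e^{ip_2t}u_t)$ has size $e^{-p_1}+e^{-p_2}=1$ and class $0$.
By Theorem \ref{Thm:uniq}, it is equivalent to $X$.
The two entries $t_1,t_2$ of an equivalence satisfy the Cuntz relations in the corner of $\psi(1)$, and $\gamma^u_t(t_j)=e^{ip_jt}t_j$.
By $\cZ$-stability, there is an invariant unital copy of $\cZ$ in $\fB$ commuting with $t_1$, $t_2$, and $u$.
So we get a morphism of size $1$ from $(\cO,\mu)$ to $\fB$.
Compose the two morphisms, and normalize the size by a character of $\IR$.
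\end{proof}

\begin{Thm}\label{Thm:class}
Let $(A,\alpha)$ and $(B,\gamma)$ be modular flows of the same inverse temperature.
If there is an invertible $x\in\KK(A,B)$ sending $[1_A]$ to $[1_B]$, then $\alpha$ and $\gamma$ are cocycle conjugate.
\end{Thm}
\begin{proof}
By Proposition \ref{Prop:exist} and Theorem \ref{Thm:range}, there is a morphism $(\psi,u)$ of size $1$ and class $[\iota]\circ x$.
The projection $q:=\psi(1)$ is properly infinite, and $[q]=[1]$ in $K_0(\fB)$.
It is also full.
Indeed, it is equivalent to $1$ modulo $J$ by Lemma \ref{Lem:modJ} for $\IC$.
The ideal it generates contains $J$, by Theorem \ref{Thm:abs} for the correspondences $\cH_{\varphi_A}\otimes J_0$.
Full properly infinite projections with the same class are equivalent.
So we may assume that $\psi$ is a unital map into $\fB$.

Reindexing preserves the size and fixes $\iota$, so it preserves the class $[\iota]\circ x$.
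By Theorem \ref{Thm:uniq} and (I1), there is a unital cocycle morphism $\Phi\colon(A,\alpha)\to(B,\gamma)$ of size $1$ with $[\iota_B\Phi]=[\iota_B]\circ x$.
In the same way, we get $\Psi\colon(B,\gamma)\to(A,\alpha)$ of size $1$ with $[\iota_A\Psi]=[\iota_A]\circ x^{-1}$.
Let $\Psi_\infty$ be the induced map of equicontinuous sequence algebras. Then
\[[\iota_A\Psi\Phi]=[\Psi_\infty]\circ[\iota_B\Phi]=[\Psi_\infty\iota_B]\circ x=[\iota_A\Psi]\circ x=[\iota_A].\]
The composite $\Psi\Phi$ has size $1$.
By Theorem \ref{Thm:uniq}, it is approximately unitarily equivalent to the identity.
The same holds for $\Phi\Psi$, and (I2) finishes the proof.
\end{proof}

This proves the uniqueness in Theorem A.

\begin{proof}[Proof of Theorem B]
Assume (2).
Then $D\rtimes_\theta\IR$ is simple, nuclear, $\cZ$-stable, and traceless, so it is a Kirchberg algebra \cite{Ror}.
Choose a nonzero projection $q$ in the domain of the generator of $\hat\theta$, and perturb $\hat\theta$ so that it fixes $q$.
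Let $\alpha$ be the resulting flow on the corner.
By Takai duality, $\hat\alpha$ is equivariantly Morita equivalent to $\theta$. So $\alpha$ is modular.
Proposition \ref{Prop:Rok} gives (1).

Assume (1). Then $\theta$ is $\cZ$-stable by \cite{Sz2}.
The central eigenvectors give contractions $u_n\in D$ with $u_n^\ast cu_n\to\hat\theta_p(c)$ for $c\in D\rtimes\IR$.
So all ideals and all tracial weights of $D\rtimes\IR$ are invariant under $\hat\theta$.
As $D$ is simple and has no $\theta$-invariant tracial weight, (2) follows.

Finally, let $(D_i,\theta_i)$ satisfy (2), with $D_1$ and $D_2$ KK-equivalent.
The crossed products are KK-equivalent by \cite{FS}.
Choose the projections $q$ so that their classes correspond.
By Theorem \ref{Thm:class}, the two modular flows are cocycle conjugate, so their dual flows are conjugate.
Hence $\theta_1$ and $\theta_2$ are equivariantly Morita equivalent.
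Since $D_1$ and $D_2$ are separable and stable, the flows are cocycle conjugate.
The converse is clear.
\end{proof}

\section{Examples and applications}
We finish the proof of Theorem A with the flows of \cite{Suz}.
The point is to choose the parameters so that an associated random walk is recurrent.

\begin{Thm}
Let $A$ be a unital Kirchberg algebra which is KK-equivalent to a simple, separable, nuclear \Cs-algebra $D_0$ with a unique tracial weight up to scalars.
Then $A$ has a modular flow.
This applies whenever $A$ satisfies the universal coefficient theorem.
\end{Thm}
\begin{proof}
The last statement holds because such algebras $D_0$ exist in the bootstrap class with arbitrary countable K-groups \cite{GL}.

Let $\cZ_0$ be the stably projectionless analogue of $\cZ$ from \cite{GL}.
Put $D:=D_0\otimes\cZ_0\otimes\IK$, with tracial weight $\tau_D$.
Choose a bounded, rationally independent sequence $(x_n)_{n\ge0}$ with $x_0x_1<0$.
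Choose weights $\pi_n>0$ with $\sum\pi_n=1$ and $\sum\pi_nx_n=0$, and put $c_n:=\pi_ne^{x_n}$.
There are automorphisms $\rho_n$ of $D$ with $\tau_D\circ\rho_n=c_n\tau_D$ (see Section 8 of \cite{Suz}).

Let $\cT$ be the Pimsner algebra of $(\rho_n)$ from Section 3 of \cite{Suz}.
Its canonical isometries $T_n$ have orthogonal ranges and satisfy $dT_n=T_n\rho_n(d)$.
Let $\gamma$ be the flow which fixes $D$ and satisfies $\gamma_t(T_n)=e^{ix_nt}T_n$.
By Theorems 4.3, 4.4, 5.1, and 7.3 of \cite{Suz}, both $\cT$ and $\cT\rtimes\IR$ are simple, $\cT$ is KK-equivalent to $D$, and $\gamma$ has a KMS weight of inverse temperature $1$.
A tracial weight on $\cT$ would force $\sum c_n\le1$, contrary to Jensen's inequality.
So $\cT\otimes\cZ$ is a Kirchberg algebra.

Let $\tau$ be a tracial weight on $\cT\rtimes\IR$.
The gauge action is approximately inner on this algebra (\cite{Suz}, proof of Theorem 4.4), so it preserves $\tau$.
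By the trace property, $\tau$ is then determined by its restriction to $D\otimes\mathrm C^\ast(\IR)$.
That restriction has the form $\tau_D\otimes e^p\,dm(p)$ for a Radon measure $m$.
The inequality $\sum T_nT_n^\ast\le1$ gives
\[\sum_n\pi_n\int g(p+x_n)\,dm(p)\le\int g\,dm\quad\text{for }g\in C_c(\IR)_+.\]
So the convolutions of $m$ with positive test functions are superharmonic for the random walk with steps $x_n$ and probabilities $\pi_n$.
This walk has bounded steps and mean zero, so it is recurrent.
Its steps generate a dense subgroup.
Hence these convolutions are constant, and $m$ is a multiple of Lebesgue measure.
Thus $\tau$ is unique up to a scalar.

By the Kirchberg--Phillips theorem \cite{Phi}, $A$ is isomorphic to the corner of $\cT\otimes\cZ$ cut by a smooth projection.
Perturb $\gamma\otimes\id_\cZ$ so that it fixes this projection, and restrict it to the corner.
\end{proof}

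\begin{Exm}
Let $2\le n<\infty$, and let $p_1,\dots,p_n>0$ generate a dense subgroup of $\IR$.
Define $\beta$ by $\sum_je^{-\beta p_j}=1$.
By \cite{KK1}, the tensor product of the corresponding quasi-free flow on $\cO_n$ with $\id_\cZ$ is $\beta$-modular.
By Theorem A, its cocycle conjugacy class depends only on $n$ and $\beta$.
\end{Exm}

\begin{Exm}
Let $\mu_\infty$ be the $\beta$-modular flow on $\cO_\infty$.
By Lemma \ref{Lem:tensor} and Theorem A, every $\beta$-modular flow $\alpha$ is cocycle conjugate to $\alpha\otimes\mu_\infty$.
This is the \Cs-algebraic form of the isomorphism $M\cong M\vt R_\infty$ for the injective factor of type III$_1$.
\end{Exm}

\end{document}
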